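\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\mathcal W}
\newcommand{\RR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\title{On the failure of dynamical localization in the disordered Hubbard model, within and beyond Hartree--Fock theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An on-site interaction is shown to destroy dynamical localization for electrons with spin, in every dimension and at every disorder strength. In the Hubbard model with a spin-independent potential, and for almost every interaction strength $U$, a flipped spin in a polarized background produces a response which propagates at least diffusively. This is proved at half filling for $d\geq1$ and near half filling for $d\geq2$. For the chain we obtain a power law at every density of the background. As a consequence, a logarithmic light cone is possible only for a set of $U$ of Hausdorff dimension zero, and for no $U\neq0$ if the hopping is also random. The diffusive bound holds as well for the linearized time-dependent Hartree--Fock equation, even when the static Hartree--Fock operator is localized.
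\end{abstract}

\section{Introduction}

At large disorder the Anderson model is dynamically localized in every dimension \cite{FS,AM,AWbook}. Several results show that localization can survive an interaction. They concern a fixed number of particles \cite{AWmulti,CS}, the $XY$ chain \cite{HSS} and the $XXZ$ chain at low energy \cite{EKS}. For certain strongly disordered spin chains, many-body localization at all energies has been derived from an assumption on level attraction \cite{Imbrie,LLA}. A dynamical signature of many-body localization is a Lieb--Robinson bound with a logarithmic light cone \cite{NR}.

For electrons at positive density the basic model is the disordered Hubbard model, whose quasi-periodic version was realized with cold atoms in \cite{Schreiber}. Hartree--Fock theory has served as a tractable substitute for it. Ducatez \cite{Duc}, Matos and Schenker \cite{MS} and Matos \cite{Matos} proved localization for self-consistent operators of the type
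\begin{equation}\label{eq:static}
h=A+v+V_{\rm eff},\qquad V_{\rm eff}(x)=\sum_y a(x,y)\langle\delta_y,F(h)\delta_y\rangle ,
\end{equation}
where $A$ is the hopping matrix and $v$ is a random potential. Moreover, \cite{Matos} gives a large disorder threshold which is stable under weak interactions. These theorems describe the evolution $e^{-ith}$, in which the mean field is frozen. They leave open whether localization persists when the mean field is allowed to evolve, and whether it persists in the Hubbard model itself.

We answer both questions in the negative. However large the disorder is, for almost every $U$ the response to a spin flip reaches distance $T^{1/2}$ by time $T$, up to a logarithm. The potential need not be random: quasi-periodic and linear potentials are covered as well.

Some failure of localization has been expected on physical grounds. Potter and Vasseur \cite{PV} argued that a non-abelian symmetry is incompatible with many-body localization, see also \cite{PHA}. Numerical work on the Hubbard chain indicates localized charge and subdiffusive spin \cite{PBZ,KPM}. Symmetry alone cannot give a proof, since the model with $U=0$ has the same symmetry and is localized. Perturbation theory does not give one either. The second order exchange coupling across a bond is proportional to $U/(U^2-(v(x)-v(y))^2)$, and at large disorder this has poles and takes both signs. We know of no earlier rigorous lower bound on transport for the Hubbard model in this regime.

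The closest rigorous results known to us are for a single particle. They concern transport generated by a critical energy in random polymer models \cite{JSS}, and diffusion generated by external noise \cite{FrSch}. The latter guided the present work. At imaginary $U$ the Hubbard Hamiltonian is a generator of dephasing \cite{MEP}, and in the sector with one flipped spin, averaging over real $U$ with a Cauchy weight amounts to making $U$ imaginary. We implement this through the spectral averaging formula of \cite{SW,CH}. The other ingredient is a construction of test vectors from flows on the set of occupied sites, modelled on Thomson's principle for electrical networks.

The many-body results are proved in fully polarized backgrounds, which have positive entropy per site away from half filling. This suffices to rule out every localization bound which is uniform over states. We prove nothing about unpolarized Gibbs states, about the electrical conductivity or about the spectral type. For non-random hopping we cannot exclude exceptional values $U\neq0$.

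\section{Model, statement of the main results and proof strategies}

Let $|x|=\sum_i|x_i|$ and $\Lambda_L=[-L,L]^d\cap\Z^d$. On the Fock space of electrons in $\Lambda=\Lambda_N$ consider
\begin{equation}\label{eq:H}
H_U=\sum_{x,y,\sigma}A(x,y)c^*_{x\sigma}c_{y\sigma}+\sum_x v(x)n_x+\frac12\sum_{x,y}a(x,y)n_xn_y+U\sum_x n_{x\up}n_{x\dn},
\end{equation}
where $n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}$ and $n_x=n_{x\up}+n_{x\dn}$. We assume the following.
\begin{enumerate}
\item $A$ is real and symmetric, $\frac12\leq|A(x,y)|\leq2$ if $|x-y|=1$, and $A(x,y)=0$ otherwise.
\item $v$ is real and
\[
\lambda^2:=\sup_{L\geq1}\frac1{|\Lambda_L|}\sum_{x,y\in\Lambda_L,\ |x-y|=1}\E\,(v(x)-v(y))^2<\infty .
\]
\item $a$ is real, symmetric and non-random, with $|a(x,y)|\leq C_a(1+|x-y|)^{-d-1}$.
\end{enumerate}
Here $A$ and $v$ may be random or deterministic, and $\E$ is the expectation over them. No independence is assumed.

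For $\nu\in(0,1]$ let $\langle\cdot\rangle_\nu$ be the product state in which each site holds one electron of spin up with probability $\nu$ and is otherwise empty. Its density matrix is a function of the particle numbers, so it is stationary. Half filling corresponds to $\nu=1$. Put $S_x^-=c^*_{x\dn}c_{x\up}$, $S_x^+=(S_x^-)^*$ and $O(t)=e^{itH_U}Oe^{-itH_U}$. The spin response function is
\begin{equation}\label{eq:G}
G_t(x,y)=\big\langle[S_x^+(t),S_y^-]\big\rangle_\nu=\big\langle S_x^+(t)S_y^-\big\rangle_\nu .
\end{equation}
The value $N=\infty$ refers to the infinite volume dynamics, which is discussed in the Appendix. We measure the response beyond distance $R$ at times of order $T$ by
\begin{equation}\label{eq:W}
\W_U(L,R,T)=\frac1T\int_0^\infty e^{-t/T}\,\frac1{|\Lambda_L|}\sum_{x\in\Lambda_L}\ \sum_{y:\,|y-x|>R}\E|G_t(x,y)|\,dt .
\end{equation}
If $U=0$ and $a=0$ then $G_t(x,y)=\nu|e^{-it(A+v)}(x,y)|^2$. In that case exponential dynamical localization of $A+v$ makes $\W_0$ exponentially small in $R$, uniformly in $L$ and $T$.

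Let $\m$ be the probability measure $dU/\pi(1+U^2)$ on $\mathbb R$. Our first result is the diffusive bound.

\begin{thm}\label{thm:diff}
There are $\nu_d\leq1$, with $\nu_d<1$ for $d\geq2$, and constants $c,C,L_0>0$ depending only on $d$ and $C_a$, for which the following holds under assumptions 1--3. If $\nu_d\leq\nu\leq1$, $L\geq L_0$, $2L\leq N\leq\infty$ and $T\geq1$, then
\begin{equation}\label{eq:main}
\m\{U:\ \W_U(L,cL,T)<c\}\leq C(1+\lambda^2)\frac{L^2}{T}.
\end{equation}
\end{thm}

In one dimension a long empty interval cannot be bypassed, and subdiffusion is predicted \cite{KPM}. We obtain a power law at every density.

\begin{thm}\label{thm:chain}
Let $d=1$, let $A$ be the adjacency matrix, $a=0$ and $|v|\leq v_0$. For every $\nu\in(0,1)$ there are $c,z,L_0>0$, depending only on $\nu$ and $v_0$, such that for $L\geq L_0$, $2L\leq N\leq\infty$ and $T\geq1$,
\begin{equation}
\m\{U:\ \W_U(L,cL,T)<c\}\leq\frac{L^z}{T}.
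\end{equation}
\end{thm}

To state the consequences, let $P_t(x)=\nu^{-1}\langle S_0^+n_{x\dn}(t)S_0^-\rangle_\nu$. This is the probability that an electron flipped at the origin is found at $x$ at time $t$. Its time averaged moments are
\[
M_p(T)=\frac1T\int_0^\infty e^{-t/T}\sum_x|x|^p\,\E P_t(x)\,dt .
\]

\begin{cor}\label{cor:main}
Let $N=\infty$. Assume the hypotheses of Theorem \ref{thm:diff} and put $z=2$, or assume those of Theorem \ref{thm:chain}.
\begin{enumerate}
\item[(i)] For almost every $U$ we have $\W_U(L,cL,T)\geq c$ for all large $L=2^k$ and all $T\geq L^z\log^2L$. If the model is translation invariant in law, then for these $U$, every $p>d$ and all large $T$,
\begin{equation}\label{eq:moments}
M_p(T)\geq c_p\,(T/\log^2T)^{(p-d)/z},\qquad c_p>0.
\end{equation}
\item[(ii)] The set of $U$ for which there exist $K,\alpha,\beta>0$ such that
\begin{equation}\label{eq:logcone}
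\E|G_t(x,y)|\leq K(1+t)^\beta e^{-|x-y|^\alpha}\quad\text{for all }x,y\text{ and }t\geq0
\end{equation}
has Hausdorff dimension zero.
\end{enumerate}
\end{cor}

\begin{Rem}
Since $|G_t(x,y)|\leq\|[S_x^+(t),S_y^-]\|$, a zero-velocity Lieb--Robinson bound or a logarithmic light cone implies \eqref{eq:logcone}. Both therefore fail for all $U$ outside a set of dimension zero. This applies in every dimension, by taking $\nu=1$.
\end{Rem}

If the hopping is random there are no exceptional values other than $U=0$.

\begin{cor}\label{cor:every}
In Theorem \ref{thm:diff} let $a=0$. Suppose that the hopping amplitudes and the values of $v$ are two independent i.i.d.\ families, each with a density $q$ such that $uq(u)$ has bounded variation. Then for every $U\neq0$ there is $C_U$ such that $\W_U(L,cL,T)\geq c$ whenever $L\geq L_0$, $N=2L$ and $T\geq C_UL^{d+2}$. In particular \eqref{eq:logcone} does not hold uniformly in the volume.
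\end{cor}

At half filling there is an exact identity in which the potential does not appear.

\begin{prop}\label{prop:exact}
Let $\nu=1$ and $N<\infty$. For every $f:\Lambda\to\mathbb R$ and $T>0$,
\begin{equation}
\int_{\mathbb R}\frac1T\int_0^\infty e^{-t/T}\,\mathrm{Re}\langle f,(G_0-G_t)f\rangle\,dt\,dU=\pi T\sum_{x,y}A(x,y)^2(f(x)-f(y))^2 .
\end{equation}
\end{prop}

Thus, for most $U$, a spin profile which varies on the scale $L$ is essentially unchanged at times $T\ll L^2$. The proof of Theorem \ref{thm:diff} exhibits such a profile which has changed by a fixed fraction when $T\gg L^2$. In this sense the exponent $2$ is exact.

We turn to Hartree--Fock theory. Let $N<\infty$, let $\Gamma$ be a one-particle density matrix on $\ell^2(\Lambda)\otimes\mathbb C^2$, and let $\Gamma(x,x)$ denote its $2\times2$ diagonal blocks. The time-dependent equation is
\begin{equation}\label{eq:tdhf}
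i\dot\Gamma=[A+v+V_\Gamma,\Gamma],\qquad V_\Gamma(x)=\sum_ya(x,y)\tr\Gamma(y,y)+U\big(\tr\Gamma(x,x)-\Gamma(x,x)\big).
\end{equation}
As in \eqref{eq:static}, the kernel $a$ enters only through its direct term. Let $h$ be a measurable solution of \eqref{eq:static}, and put $\gamma=F(h)$ and $\rho(x)=\gamma(x,x)$. Then $\Gamma=\gamma\oplus0$ is a stationary solution for every $U$. Linearizing around it, we find for the block $\Psi=\Gamma_{\dn\up}$
\begin{equation}\label{eq:lin}
i\dot\Psi=[h,\Psi]+U\big(\rho\Psi-(\operatorname{diag}\Psi)\gamma\big).
\end{equation}
An infinitesimal spin rotation at $y$ corresponds to $\Psi_0=\mathbf 1_y\gamma$, where $\mathbf 1_y$ is the projection onto $\delta_y$. The Hartree--Fock response function is $G_t(x,y)=\Psi_t(x,x)$.

\begin{thm}\label{thm:HF}
Suppose that assumptions 1--3 hold and that $\varepsilon\leq\gamma\leq1$ for some $\varepsilon>0$. Then the Hartree--Fock response function satisfies \eqref{eq:main} for $2L\leq N<\infty$, in every dimension, with constants depending only on $d$, $C_a$ and $\varepsilon$.
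\end{thm}

\begin{Rem}
If $v$ is bounded, Theorem \ref{thm:HF} applies to the Fermi--Dirac function at every positive temperature and every chemical potential. For unbounded $v$ it applies whenever $\varepsilon\leq F\leq1$. This includes operators $h$ which are dynamically localized by \cite[Theorem 1]{Matos}.
\end{Rem}

\begin{Rem}
For $\nu=1$ and $a=0$, equation \eqref{eq:lin} with $\gamma=1$ is the exact Schr\"odinger equation for the flipped electron and the hole which it leaves. After conjugation by $(-1)^{|y|}$ its generator is
\[
(A+v)\otimes1+1\otimes(A-v)-U\delta_{xy}+U .
\]
Hence two particles with a contact interaction and opposite random potentials obey \eqref{eq:moments} with $z=2$. With equal potentials they are localized at large disorder \cite{AWmulti,CS}.
\end{Rem}

\subsection{Proof strategy: a positive perturbation and a flow}

The proofs have four steps.
\begin{enumerate}
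\item[(i)] We write $G_t$ as a matrix element of $e^{-it\HH_U}$, where $\HH_U=\HH_0+UD$ and $D\geq0$. Positivity holds because the background contains no doubly occupied site.
\item[(ii)] After averaging over $U$, a vector in $\ran D+\ran\HH_0$ has spectral weight $O(1/T)$ at frequencies below $1/T$.
\item[(iii)] We find such a vector which has a large overlap with a spin profile of width $L$. That profile must then relax.
\item[(iv)] Since the total spin is conserved, the profile can relax only if the response extends over distances of order $L$.
\end{enumerate}
Section \ref{sec:avg} contains the first two steps and Section \ref{sec:transport} contains the last. The third step is carried out in Sections \ref{sec:flow}--\ref{sec:rest}, once for each theorem. We work with $N<\infty$ and pass to the limit in the Appendix. The letter $C$ denotes constants which depend only on the parameters listed in the theorem being proved.

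\section{Averaging over the interaction strength}\label{sec:avg}

Both response functions have the following structure. There is a finite dimensional Hilbert space $\mathcal H$ with self-adjoint operators $\HH_U=\HH_0+UD$, where $0\leq D\leq1$. There are also orthogonal vectors $(s_x)_{x\in\Lambda}$ of norm at most one, independent of $U$, such that
\begin{equation}\label{eq:structure}
G_t(x,y)=\langle s_x,e^{-it\HH_U}s_y\rangle,\qquad\HH_U\sum_{x\in\Lambda}s_x=0 .
\end{equation}
For Hartree--Fock theory this is shown in Section \ref{sec:rest}.

For the Hubbard model, let $\mathcal F_k$ be the subspace with exactly $k$ electrons of spin down. The space $\mathcal F_0$ has the occupation basis $|X\rangle$, $X\subset\Lambda$. Write $\mathbf P$ and $\mathbf E$ for the law and the expectation under which each site belongs to $X$ independently with probability $\nu$. Let $\mathcal H$ be the space of linear maps $O:\mathcal F_0\to\mathcal F_1$, with
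\[
\langle O,O'\rangle=\langle O^*O'\rangle_\nu=\mathbf E\,\langle X|O^*O'|X\rangle .
\]
If $\nu=1$ we divide by the null vectors. To avoid confusion, operator norms on Fock space are written $\|\cdot\|_{\rm op}$.

Set $\HH_UO=H_UO-OH_U$. This operator is self-adjoint because the density matrix of the state commutes with $H_U$. The operator $\sum_xn_{x\up}n_{x\dn}$ vanishes on $\mathcal F_0$ and is a projection on $\mathcal F_1$. Therefore $\HH_U=\HH_0+UD$, where $D$ is left multiplication by this projection. The vectors $s_x=S_x^-$ are orthogonal and $\|s_x\|^2=\nu$. The two identities in \eqref{eq:structure} follow from stationarity and from $[H_U,\sum_xS_x^-]=0$, respectively.

In the general setting \eqref{eq:structure} we define
\begin{align}
\Pi_U&=(1+T^2\HH_U^2)^{-1}=\frac1T\int_0^\infty e^{-t/T}\cos(t\HH_U)\,dt,\\
\|\Xi\|_-^2&=\inf\big\{\|\xi\|^2+\|\zeta\|^2:\ \Xi=\HH_0\xi+D^{1/2}\zeta\big\}.
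\end{align}
The quantity $\|\cdot\|_-$ may be infinite. It satisfies the triangle inequality and does not depend on $U$. The first assertion of the next lemma is the standard spectral averaging formula \cite{SW,CH}.

\begin{lem}\label{lem:avg}
For $\zeta\in\ran D$ and $T>0$,
\begin{equation}\label{eq:avg}
\int_{\mathbb R}\langle D^{1/2}\zeta,\Pi_UD^{1/2}\zeta\rangle\,dU=\frac\pi T\|\zeta\|^2 .
\end{equation}
For every $\Xi\in\mathcal H$ and $T\geq1$,
\begin{equation}\label{eq:avg2}
\int\langle\Xi,\Pi_U\Xi\rangle\,d\m(U)\leq\frac6T\|\Xi\|_-^2 .
\end{equation}
\end{lem}

\begin{proof}
On $\ran D$ let $Y(U)=D^{1/2}(\HH_U-i/T)^{-1}D^{1/2}$. Its imaginary part is $TD^{1/2}\Pi_UD^{1/2}>0$, so it is invertible. The resolvent identity gives $Y(U)=(U-Z)^{-1}$, where $Z=-Y(0)^{-1}$ has positive imaginary part. The function $(U-Z)^{-1}-(U-Z^*)^{-1}$ is $O(U^{-2})$ at infinity. Closing the contour in the upper half plane shows that its integral is $2\pi i$. This proves \eqref{eq:avg}.

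Now let $\Xi=\HH_0\xi+D^{1/2}\zeta$, where we may take $\zeta\in\ran D$. Then $\Xi=\HH_U\xi-UD\xi+D^{1/2}\zeta$. Since $\HH_U\Pi_U\HH_U\leq T^{-2}$,
\[
\langle\Xi,\Pi_U\Xi\rangle\leq3T^{-2}\|\xi\|^2+3U^2\langle D\xi,\Pi_UD\xi\rangle+3\langle D^{1/2}\zeta,\Pi_UD^{1/2}\zeta\rangle .
\]
Both $d\m$ and $U^2d\m$ are bounded by $dU/\pi$, so \eqref{eq:avg2} follows from \eqref{eq:avg}.
\end{proof}

We fix a spin profile. Let $\chi(x)=\prod_i\cos^2(\pi x_i/2L)$ on $\Lambda_L$ and $\chi=0$ elsewhere, so that $\chi$ is supported in $\Lambda_{L-1}$. Put
\[
\nabla_i\chi(x)=\chi(x)-\chi(x-e_i),\qquad f=-L\nabla_1\chi,\qquad s(f)=\sum_xf(x)s_x .
\]
The function $f$ is supported in $\Lambda_L$. With constants depending only on $d$,
\begin{equation}\label{eq:f}
|f|\leq C,\qquad|f(x)-f(y)|\leq C|x-y|/L,\qquad C^{-1}L^d\leq\|f\|^2\leq CL^d .
\end{equation}
The relaxation of this profile is measured by
\begin{equation}\label{eq:R}
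\RR_U(L,T)=\frac{\E\langle s(f),(1-\Pi_U)s(f)\rangle}{\|f\|^2}=\frac1{T\|f\|^2}\int_0^\infty e^{-t/T}\,\E\,\mathrm{Re}\langle f,(G_0-G_t)f\rangle\,dt .
\end{equation}
It lies in $[0,1]$ and is nondecreasing in $T$. Since $\|e^{-it\HH_U}-e^{-it\HH_{U'}}\|\leq t|U-U'|$, we also have
\begin{equation}\label{eq:lip}
|\RR_U(L,T)-\RR_{U'}(L,T)|\leq T|U-U'| .
\end{equation}

\begin{lem}\label{lem:test}
Suppose that a vector $\Xi$, independent of $U$, satisfies
\begin{equation}\label{eq:test}
\mathrm{Re}\langle s(f),\Xi\rangle\geq\tfrac12\|f\|^2,\qquad\|\Xi\|\leq K\|f\|,\qquad\E\|\Xi\|_-^2\leq\tau\|f\|^2 .
\end{equation}
Then, with $c_1=(4K)^{-2}$, we have for all $T\geq1$
\begin{equation}\label{eq:Rbound}
\m\{U:\ \RR_U(L,T)<c_1\}\leq96\,\tau/T .
\end{equation}
\end{lem}

\begin{proof}
Insert $1=\Pi_U+(1-\Pi_U)$ in the first condition. Both summands lie between $0$ and $1$, and $\|s(f)\|\leq\|f\|$. The Cauchy--Schwarz inequality gives
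\[
\tfrac12\|f\|^2\leq\|f\|\big(\E\langle\Xi,\Pi_U\Xi\rangle\big)^{1/2}+K\|f\|^2\,\RR_U(L,T)^{1/2}.
\]
Hence $\RR_U<c_1$ implies $\E\langle\Xi,\Pi_U\Xi\rangle\geq\|f\|^2/16$. Now use \eqref{eq:avg2} and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exact}]
Let $f$ be arbitrary. Only the hopping fails to commute with $S_x^-$, so
\[
\zeta:=\HH_Us(f)=\sum_{x,y}A(x,y)(f(y)-f(x))\,c^*_{x\dn}c_{y\up}
\]
does not depend on $U$. For $\nu=1$ the vectors $c^*_{x\dn}c_{y\up}$ with $x\neq y$ are orthonormal and belong to $\ran D$. Since $1-\Pi_U=T^2\HH_U\Pi_U\HH_U$, formula \eqref{eq:avg} gives
\[
\int_{\mathbb R}\langle s(f),(1-\Pi_U)s(f)\rangle\,dU=\pi T\|\zeta\|^2 .\qedhere
\]
\end{proof}

\section{From relaxation to transport}\label{sec:transport}

\begin{lem}\label{lem:geom}
There is $C_0\geq1$, depending only on $d$, such that for $1\leq R\leq L$
\[
\RR_U(L,T)\leq C_0\big(R/L+\W_U(L,R,T)\big).
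\]
\end{lem}

\begin{proof}
By \eqref{eq:structure}, the matrix $\Delta=G_0-G_t$ has norm at most $2$ on $\ell^2(\Lambda)$ and has zero row sums. Off the diagonal it equals $-G_t$.

Partition $\Lambda_L$ into at most $C(L/R)^d$ boxes $Q$ of side at most $2R$. Choose $x_Q\in Q$, and let $Q^+$ be the set of sites of $\Lambda$ within distance $R$ of $Q$. Since $\Delta$ annihilates constants,
\[
\langle\mathbf 1_Qf,\Delta f\rangle=\big\langle\mathbf 1_Qf,\Delta\mathbf 1_{Q^+}(f-f(x_Q))\big\rangle+\big\langle\mathbf 1_Qf,\Delta\mathbf 1_{\Lambda\setminus Q^+}(f-f(x_Q))\big\rangle .
\]
By \eqref{eq:f} and the norm bound, the first term has modulus at most $CR^d\cdot R/L$. The second has modulus at most $C\sum_{x\in Q}\sum_{|y-x|>R}|G_t(x,y)|$. Sum over $Q$ and insert the result in \eqref{eq:R}.
\end{proof}

Given $c_1\in(0,1]$, put $c=c_1/4C_0$. For $L\geq1/c$ the lemma shows that
\begin{equation}\label{eq:imply}
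\RR_U(L,T)\geq c_1/2\quad\Longrightarrow\quad\W_U(L,cL,T)\geq c .
\end{equation}
Each of the three theorems is thereby reduced to finding a vector which satisfies \eqref{eq:test}, with $K\geq1$ independent of $L$ and with a suitable $\tau$.

\section{Flows on the occupied sites: Proof of Theorem \ref{thm:diff}}\label{sec:flow}

Call a site $x$ \emph{defective} if $x$ or one of its neighbors does not belong to $X$. For a bond $b$, let $X^b$ be obtained from $X$ by exchanging the occupations at the two ends of $b$. The configurations $X$ and $X^b$ have the same law.

\begin{lem}\label{lem:flow}
Let $\nu=1$, or let $d\geq2$ and let $\nu$ be close enough to $1$. There are real functions $j_i(x)=j_i(x;X)$ of $X\subset\Lambda$, for $1\leq i\leq d$ and $x\in\Z^d$, with the following properties.
\begin{enumerate}
\item[(a)] $\sum_i\big(j_i(x)-j_i(x-e_i)\big)=0$ and $\mathbf Ej_i(x)=\delta_{i1}$.
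\item[(b)] Almost surely, $j_i(x)=0$ at every defective $x\in\Lambda_{N-1}$.
\item[(c)] $\mathbf Ej_i(x)^2+\sum_{b\subset\Lambda}\mathbf E\big(j_i(x;X^b)-j_i(x;X)\big)^2\leq C$, where $C$ depends only on $d$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\nu=1$ take $j_i=\delta_{i1}$. Otherwise we first work with a configuration $X\subset\Z^d$ and use a stream function. Join every defective site $x$ to $x-e_1$ and to $x-e_2$. Let $\mathcal C(x)$ be the component of $x$ in the resulting graph, and let $r(x)=\sup\{|y-x|:y\in\mathcal C(x)\}$.

A self-avoiding path of $n$ steps in this graph lies in a coordinate plane and contains at least $n/2$ defective sites. Among them we can select $n/26$ at mutual distances larger than $2$, and such sites are defective independently. Thus, for $\nu$ close to $1$,
\[
\mathbf P(r(x)\geq n)\leq4^n\big((2d+1)(1-\nu)\big)^{n/26}\leq2^{-n}.
\]
Define $\psi(x)=\min\{y_2:y\in\mathcal C(x)\}$ and
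\[
j_1(x)=\psi(x)-\psi(x-e_2),\qquad j_2(x)=\psi(x-e_1)-\psi(x),\qquad j_i=0\quad(i\geq3).
\]
This field has zero divergence and vanishes at defective sites. The variables $\psi(x)-x_2$ are identically distributed and bounded in modulus by $r(x)$. This gives the stated means and the bound on $\mathbf Ej_i(x)^2$.

The component $\mathcal C(x)$ is the same for $X$ and $X^b$ unless $r(x)\geq\operatorname{dist}(x,b)-2$. By the Cauchy--Schwarz inequality,
\[
\mathbf E\big(\psi(x;X^b)-\psi(x;X)\big)^2\leq4\big(\mathbf Er(x)^4\big)^{1/2}\,\mathbf P\big(r(x)\geq\operatorname{dist}(x,b)-2\big)^{1/2},
\]
which is summable over $b$. Finally, replace $j$ by its conditional expectation given $X\cap\Lambda$. This preserves (a) and (b), and it preserves (c) by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diff}]
We regard functions of $X$ as diagonal operators on $\mathcal F_0$. For an edge $e=(x,y)$ with $y=x+e_i$ let
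\[
O_e=A(x,y)^{-1}\,n_{x\up}c^*_{x\dn}c_{y\up},\qquad J_e=L\chi(x)j_i(x),
\]
and define
\[
\xi=\sum_eO_eJ_e,\qquad\Xi=(1-D)\HH_0\xi .
\]

We first compute $\Xi$. The operator $O_e$ leaves $x$ doubly occupied. Hence $(1-D)\xi=0$, and $\Xi$ is the part of $H_0\xi$ without a doubly occupied site. Suppose that $J_e(X)\neq0$. By Lemma \ref{lem:flow}(b), the state $O_e|X\rangle$ has two electrons at $x$, none at $y$, and an electron of spin up at every other neighbor of $x$. A term of $H_0$ can then remove the double occupancy only by moving an electron from $x$ to $y$. The two possibilities give
\[
c^*_{y\dn}c_{x\dn}\,c^*_{x\dn}c_{y\up}|X\rangle=S_y^-|X\rangle,\qquad c^*_{y\up}c_{x\up}\,c^*_{x\dn}c_{y\up}|X\rangle=-S_x^-|X\rangle .
\]
Using Lemma \ref{lem:flow}(a), we conclude that
\[
\Xi=\sum_{e=(x,y)}(S_y^--S_x^-)J_e=\sum_xS_x^-g(x),\qquad g(x)=-L\sum_i\nabla_i\chi(x)\,j_i(x-e_i).
\]
The function $g(x)$ vanishes when $x\notin X$, and $\mathbf Eg(x)=f(x)$. Therefore
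\[
\langle s(f),\Xi\rangle=\|f\|^2,\qquad\|\Xi\|^2=\sum_x\mathbf Eg(x)^2\leq C\|f\|^2 .
\]

It remains to estimate $\|\Xi\|_-^2$, which is at most $\|\xi\|^2+\|\HH_0\xi\|^2$ because $D$ is a projection. We have
\[
\HH_0\xi=\sum_e\big([H_0,O_e]J_e+O_e[H_0,J_e]\big).
\]
In the term indexed by $e=(x,y)$, the electron of spin down is within distance one of $x$. Each term is thus orthogonal to all but a bounded number of the others. The same is true of the terms of $\xi$. By assumptions 1 and 3,
\[
\|[H_0,O_e]\|_{\rm op}\leq C(1+|v(x)-v(y)|).
\]
Moreover,
\[
[H_0,J_e]|X\rangle=\sum_b\pm A(b)\big(J_e(X)-J_e(X^b)\big)|X^b\rangle ,
\]
and the nonzero terms of this sum are orthogonal. Lemma \ref{lem:flow}(c) now yields
\[
\E\big(\|\xi\|^2+\|\HH_0\xi\|^2\big)\leq CL^2\sum_{e=(x,y)\subset\Lambda_L}\big(1+\E(v(x)-v(y))^2\big)\leq C(1+\lambda^2)L^2\|f\|^2 .
\]
Thus \eqref{eq:test} holds with $\tau=C(1+\lambda^2)L^2$. Lemma \ref{lem:test} and \eqref{eq:imply} finish the proof.
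\end{proof}

\section{Three-electron identities: Proof of Theorem \ref{thm:chain}}\label{sec:chain}

In one dimension the flow has to cross empty intervals. We show that two electrons can exchange their spins across such an interval at a cost which is exponential in its length. A third electron is used to start a recursion.

Let $\ell=\lceil2\log L/|\log(1-\nu)|\rceil$, and let $L$ be so large that $2\ell+2\leq L$. Define
\[
\Theta_r(w,x)=c^*_{w\up}\big(c^*_{x\up}c^*_{x+r,\dn}+c^*_{x+r,\up}c^*_{x\dn}\big),
\]
so that $\|\Theta_r(w,x)\|_{\rm op}\leq2$. Let $\mathcal B$ be the space of operators on $\mathcal F_0$, with norm $\|B\|^2=\langle B^*B\rangle_\nu$. We write $\operatorname{ad}=[H_0,\cdot\,]$. This map is self-adjoint on $\mathcal B$. For $\Theta:\mathcal F_0\to\mathcal F_1$ and $B\in\mathcal B$,
\begin{equation}\label{eq:leibniz}
\|\Theta B\|\leq\|\Theta\|_{\rm op}\|B\|,\qquad\HH_0(\Theta B)=(\operatorname{ad}\Theta)B+\Theta\operatorname{ad}B .
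\end{equation}

\begin{lem}\label{lem:three}
There is $M\geq1$, depending only on $v_0$, such that
\[
\|\Theta_r(w,x)B\|_-\leq3M^r2^{|x-w|}\|B\|
\]
for all $B\in\mathcal B$, $0\leq r\leq\ell$ and $|w|,|x|\leq L+2\ell-r$.
\end{lem}

\begin{proof}
Let $\Omega=6(2+v_0)$, and let $\mathcal B_0$ be the spectral subspace of $\mathcal B$ on which $|\operatorname{ad}|\leq\Omega$. We treat $\mathcal B_0$ and its orthogonal complement separately.

Suppose first that $B\perp\mathcal B_0$, and write $\Theta=\Theta_r(w,x)$. Since $H_0$ is quadratic, $\operatorname{ad}$ maps a product of three creation operators to a combination of such products. The moduli of the coefficients sum to at most $3(2+v_0)$. Hence $\|\operatorname{ad}^k\Theta\|_{\rm op}\leq2(\Omega/2)^k$, and the series
\[
\xi=\sum_{k\geq0}(-1)^k(\operatorname{ad}^k\Theta)\,\operatorname{ad}^{-k-1}B
\]
converges, with $\|\xi\|\leq4\|B\|/\Omega$. By \eqref{eq:leibniz} the series for $\HH_0\xi$ telescopes to $\Theta B$. Thus $\|\Theta B\|_-\leq\|B\|$.

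For the remaining part put
\[
\mathcal N(\Theta)=\sup\{\|\Theta B\|_-:\ B\in\mathcal B_0,\ \|B\|\leq1\}.
\]
It suffices to show that $\mathcal N(\Theta_r(w,x))\leq2M^r2^{|x-w|}$ in the stated range. From \eqref{eq:leibniz},
\begin{equation}\label{eq:Nad}
\mathcal N(\operatorname{ad}\Theta)\leq\|\Theta\|_{\rm op}+\Omega\,\mathcal N(\Theta).
\end{equation}
The operators $\Theta_0(w,x)$ and $\Theta_r(w,w)=c^*_{w\up}c^*_{w+r,\up}c^*_{w\dn}$ create a doubly occupied site. Therefore
\begin{equation}\label{eq:start}
\mathcal N(\Theta_0(w,x))\leq2,\qquad\mathcal N(\Theta_r(w,w))\leq2 .
\end{equation}
In particular the claim holds for $r=0$.

Assume it up to level $r$, and let $|w|,|x|\leq L+2\ell-r-1$. All sites which appear below lie in $\Lambda$, and
\begin{align*}
\operatorname{ad}\Theta_r(w,x)={}&\Theta_{r+1}(w,x)+\Theta_{r+1}(w,x-1)+\Theta_{r-1}(w,x)+\Theta_{r-1}(w,x+1)\\
&+\Theta_r(w+1,x)+\Theta_r(w-1,x)+\big(v(w)+v(x)+v(x+r)\big)\Theta_r(w,x).
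\end{align*}
For $r=0$ the two terms of level $-1$ repeat the two terms of level $1$. In either case \eqref{eq:Nad} and the induction hypothesis give
\[
\mathcal N\big(\Theta_{r+1}(w,x)+\Theta_{r+1}(w,x-1)\big)\leq C_1M^r2^{|x-w|},
\]
where $C_1$ depends only on $v_0$. Up to sign, $\Theta_{r+1}(w,x)$ is the sum of $\Theta_{r+1}(w,w)$ and an alternating sum of these pairs over the positions between $w$ and $x$. By \eqref{eq:start},
\[
\mathcal N(\Theta_{r+1}(w,x))\leq2+2C_1M^r2^{|x-w|}.
\]
The induction closes with $M=C_1+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
For $w<x<y$ let $I_{wxy}$ be the indicator of the event $X\cap[w,y]=\{w,x,y\}$. The anticommutation relations give
\[
\Theta_{y-x}(w,x)\,c_{y\up}c_{x\up}c_{w\up}I_{wxy}=(S_y^--S_x^-)I_{wxy}.
\]
Define
\[
\Xi=L\sum_x\chi(x)\sum_{x-\ell\leq w<x<y\leq x+\ell}(S_y^--S_x^-)I_{wxy}.
\]
By Lemma \ref{lem:three}, $\|\Xi\|_-\leq6L^2\ell^2(2M)^\ell$. For large $L$ the third condition in \eqref{eq:test} therefore holds with $96\tau=L^z$, where
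\[
z=4+\frac{4\log(2M)}{|\log(1-\nu)|}.
\]

To check the other two conditions, write $\Xi=\sum_yS_y^-g(y)$. Here $|g(y)|\leq L$, and $g(y)=0$ unless $y\in X\cap\Lambda_{2L}$. Extend $X$ to a random subset of $\Z$, let $y_-$ be the last occupied site before $y$, and put
\[
g^0(y)=L\,\mathbf 1_{\{y\in X\}}\big(\chi(y_-)-\chi(y)\big).
\]
Then $g(y)=g^0(y)$ unless $y\in X$ and one of the two gaps before $y$, or the gap after $y$, exceeds $\ell$. This event has probability at most $3(1-\nu)^\ell\leq3L^{-2}$.

The gap $y-y_-$ is geometric with mean $1/\nu$ and is independent of the event $y\in X$. Also,
\[
\chi(y-k)-\chi(y)=-k\nabla_1\chi(y)+O(k^2/L^2).
\]
It follows that $\mathbf Eg(y)^2\leq C$ and $\mathbf Eg(y)=f(y)+O(1/L)$. Hence $\|\Xi\|^2\leq C\|f\|^2$ and $\langle s(f),\Xi\rangle=\|f\|^2+O(1)$. For large $L$ this proves \eqref{eq:test}. We conclude by Lemma \ref{lem:test} and \eqref{eq:imply}.
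\end{proof}

\section{Proof of Theorem \ref{thm:HF} and of Corollaries \ref{cor:main} and \ref{cor:every}}\label{sec:rest}

\begin{proof}[Proof of Theorem \ref{thm:HF}]
Let $\mathcal H$ be the space of matrices on $\ell^2(\Lambda)$ with the Hilbert--Schmidt inner product. The vectors $s_x=\mathbf 1_x\gamma^{1/2}$ are orthogonal, and
\[
\|s_x\|^2=\rho(x)\in[\varepsilon,1],\qquad\langle s_x,\Phi\rangle=(\Phi\gamma^{1/2})(x,x).
\]
Since $\gamma$ commutes with $h$, the substitution $\Psi=\Phi\gamma^{1/2}$ turns \eqref{eq:lin} into $i\dot\Phi=(\HH_0+UD)\Phi$, where
\[
\HH_0\Phi=[h,\Phi],\qquad D\Phi=\rho\Phi-\sum_x\langle s_x,\Phi\rangle s_x .
\]
On the matrices supported in row $x$, the operator $D$ is $\rho(x)$ times the projection orthogonal to $s_x$. Thus $\ker D$ is spanned by the $s_x$, and $\varepsilon\leq D\leq1$ on $\ran D$. Moreover $\sum_xs_x=\gamma^{1/2}$ commutes with $h$. This proves \eqref{eq:structure}.

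Let $Z$ be the matrix whose only nonzero entries are $Z(x,x+e_1)=L\chi(x)/A(x,x+e_1)$, and let $\xi=Z\gamma^{-1/2}$. Then
\[
\langle s_x,\HH_0\xi\rangle=[h,Z](x,x)=f(x).
\]
The projection of $\HH_0\xi$ onto $\ker D$ is therefore $\Xi=\sum_x\rho(x)^{-1}f(x)s_x$. It satisfies
\[
\langle s(f),\Xi\rangle=\|f\|^2,\qquad\|\Xi\|^2\leq\varepsilon^{-1}\|f\|^2 .
\]
The difference $\HH_0\xi-\Xi$ lies in $\ran D$ and has norm at most $\|\HH_0\xi\|$. Since $V_{\rm eff}$ is bounded by assumption 3,
\[
\E\|\Xi\|_-^2\leq\varepsilon^{-1}\E\|Z\|^2+\varepsilon^{-2}\E\|[h,Z]\|^2\leq C(1+\lambda^2)L^2\|f\|^2 .
\]
Lemma \ref{lem:test} and \eqref{eq:imply} apply once more.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In both cases we have proved
\begin{equation}\label{eq:Rz}
\m\{U:\ \RR_U(L,T)<c_1\}\leq C_2L^z/T,
\end{equation}
with $C_2$ independent of $L$ and $T$.

(i) Take $L=2^k$ and $T=L^z\log^2L$. The right side of \eqref{eq:Rz} is summable in $k$. The Borel--Cantelli lemma, the monotonicity of $\RR_U$ in $T$ and \eqref{eq:imply} give the first assertion.

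Since $S_x^+=S_x^+n_{x\dn}$, the Cauchy--Schwarz inequality gives $|G_t(x,0)|^2\leq P_t(x)$. Translation invariance gives $\E|G_t(x,y)|=\E|G_t(x-y,0)|$. Hence
\[
c^2\leq\W_U(L,cL,T)^2\leq M_p(T)\sum_{|x|>cL}|x|^{-p}.
\]
The last sum is $O(L^{d-p})$. Choosing the largest $L=2^k$ with $L^z\log^2L\leq T$, we obtain \eqref{eq:moments}.

(ii) Fix a bounded interval $I$ and an integer $n>z$, and put $T=L^n$. Let
\[
E_L=\{U\in I:\ \RR_U(L,T)<c_1/2\}.
\]
By \eqref{eq:lip}, the interval of radius $c_1/2T$ around a point of $E_L$ is contained in the set in \eqref{eq:Rz}. A maximal $c_1/T$-separated subset of $E_L$ therefore has $O(L^z)$ points. So $E_L$ is covered by $O(L^z)$ intervals of length $2c_1L^{-n}$, and $\limsup_kE_{2^k}$ has Hausdorff dimension at most $z/n$.

If $U\in I$ satisfies \eqref{eq:logcone}, then $\W_U(L,cL,L^n)\to0$. By \eqref{eq:imply}, $U\in E_L$ for all large $L$. Since $n$ and $I$ are arbitrary, the claim follows.
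\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:every}]
Write $\RR(U,T;A,v)\in[0,1]$ for the quantity \eqref{eq:R} before the expectation is taken. Since $a=0$, scaling and monotonicity in $T$ give, for $\theta\geq1$,
\[
\RR(U,T;\theta A,\theta v)=\RR(U/\theta,\theta T;A,v)\geq\RR(U/\theta,T;A,v).
\]
Multiplication of a random variable by $\theta$ is a translation by $\log\theta$ in the variable $\log|u|$. Since $uq(u)$ has bounded variation, this changes its law by $O(\theta-1)$ in total variation. There are $O(L^d)$ variables in $\Lambda_{2L}$. Hence there is $\delta>0$, independent of $L$, such that
\[
\RR_U(L,T)\geq\RR_{U/\theta}(L,T)-c_1/2\qquad\text{for }1\leq\theta\leq1+\delta L^{-d}.
\]
For $U\neq0$ these values of $U/\theta$ fill a set of $\m$-measure at least $c_UL^{-d}$, with $c_U>0$. If $T\geq C_UL^{d+2}$ with $C_U$ large, then by \eqref{eq:Rbound} one of them satisfies $\RR_{U/\theta}(L,T)\geq c_1$. Now apply \eqref{eq:imply}.
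\end{proof}

\appendix
\section{Appendix: the infinite volume}

We use the following standard result \cite[Section 3]{NSY}. Consider an even interaction of lattice fermions which depends continuously on time. Suppose that its one-site terms are uniformly bounded and that its two-site terms are bounded by a constant times $(1+|x-y|)^{-d-1}$. Then the finite volume evolutions of a local observable converge in norm. Moreover, for even one-site observables $O_x$ and $O'_y$ of norm at most one,
\begin{equation}\label{eq:LR}
\|[O_x(t),O'_y]\|_{\rm op}\leq K(t)(1+|x-y|)^{-d-1},
\end{equation}
with $K(t)$ independent of the volume.

This applies to \eqref{eq:H} even if $v$ is unbounded. Indeed, passing to the interaction picture with respect to $\sum_xv(x)n_x$ only multiplies the hopping amplitudes by phases, and it leaves $S_x^\pm$ and $n_{x\sigma}$ unchanged.

Consequently $G_t(x,y)$ converges as $N\to\infty$. We define $\RR_U(L,T)$ for $N=\infty$ by the last expression in \eqref{eq:R}. By dominated convergence it is the limit of the finite volume quantities. It is therefore nondecreasing in $T$ and satisfies \eqref{eq:lip}, and \eqref{eq:Rbound} passes to the limit by Fatou's lemma.

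The bound $\|G_t\|\leq1$ also persists. By \eqref{eq:LR}, so does the identity $\sum_yG_t(x,y)=\nu$, with an absolutely convergent sum. These are the only properties of $G_t$ used in Lemma \ref{lem:geom}. Theorems \ref{thm:diff} and \ref{thm:chain}, together with \eqref{eq:Rz}, thus hold for $N=\infty$.

\end{document}
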